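# Transportation cost spaces close to $\ell_1^N$: a metric characterization and the sharp logarithmic bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an $n$-point metric space $M$, let $d_1(M)$ be the Banach–Mazur distance from its transportation cost space to $\ell_1^{n-1}$. We show that $d_1(M)$ is polynomially equivalent to an explicit tree parameter of $M$, which is the value of a linear program. This solves a problem of Dilworth, Kutzarova and Ostrovskii, which Medina and Tresch had solved for stochastic bases only. We also prove the sharp universal bound $d_1(M)=O(\log n)$, answering a question of Medina and Tresch.

## 1. Introduction

Let $(M,d)$ be a metric space with $n\ge2$ points. Its transportation cost space $\mathcal F(M)$ consists of the real functions on $M$ with sum zero. The unit ball is the convex hull of the vectors $m_{xy}=(\delta_x-\delta_y)/d(x,y)$. Put
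$$d_1(M)=d_{BM}(\mathcal F(M),\ell_1^{n-1}).$$
We write $a\lesssim b$ if $a$ is at most an absolute constant times $b$.

### Previous results

Dilworth, Kutzarova and Ostrovskii [DKO20, Problem 2.6] asked for a condition on $M$ equivalent to $d_1(M)$ being small. Medina and Tresch [MT] gave a partial solution. Their main theorem expresses, in terms of random trees, the best $\ell_1$-distortion $sd_1(M)\ge d_1(M)$ of a *stochastic* basis. Aliaga and Medina [AM] recently showed that bounded $d_1$ does not force bounded Nagata dimension. The problem itself remained open.

Let $\mathrm{STD}(M)$ be the least expected distortion of a random dominating tree metric on $M$. Then $\mathcal F(M)$ is $\mathrm{STD}(M)$-isomorphic to an $O(\mathrm{STD}(M))$-complemented *subspace* of $\ell_1$ (see [MT, §1.3]), and $\mathrm{STD}(M)\lesssim\log n$ [FRT]. This does not by itself bound $d_1(M)$. Whether well-complemented subspaces of $\ell_1^m$ are close to $\ell_1$-spaces of their own dimension is the finite-dimensional $P_\lambda$ problem, which is open [BM, Problem 23].

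Medina and Tresch [MT, §4.1] asked whether $d_1(M)\lesssim\log n$ always holds. The order $\log n$ is attained by diamond graphs [DKO20] and Laakso graphs [DKO21, MT]. Logarithmic lower bounds also hold for planar grids and many recursive families [GO]. The only general upper bounds in terms of $n$ that I know of are powers of $n$.

### New results

A *flow* is an antisymmetric function $\varphi$ on $M\times M$. Its cost and boundary are
$$\|\varphi\|=\sum_{\{a,b\}}d(a,b)|\varphi(a,b)|,\qquad \partial\varphi=\sum_{\{a,b\}}\varphi(a,b)(\delta_a-\delta_b).$$
For a tree $T$ with vertex set $M$, let $[x,y]_T$ be the unit flow along the path from $x$ to $y$. Define
$$\tau(M)=\min_p\ \max_{x\ne y}\ \frac{\big\|\sum_Tp(T)\,[x,y]_T\big\|}{d(x,y)},\tag{1}$$
where $p$ ranges over real weights on these trees with $\sum_Tp(T)=1$. By the triangle inequality, $\tau(M)\le\mathrm{STD}(M)$.

For comparison, restrict (1) to the distributions in which the points are ordered and each point after the first independently chooses an earlier parent. The result is $sd_1(M)$, by [MT, Proposition 3.1 and Lemma 3.5].

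The *separation modulus* $\sigma(M)$ is the least $\sigma\ge1$ with the following property. For each $r>0$ there is a random partition of $M$ into sets of diameter at most $r$ that separates each pair $x,y$ with probability at most $\sigma d(x,y)/r$.

**Theorem A.** For every finite metric space $M$,
$$\tau(M)\le d_1(M)\lesssim\tau(M)^6 .$$
More precisely, $\sigma(M)\lesssim\tau(M)$, and $d_1(S)\lesssim\tau(M)^2\sigma(M)^4$ for every $S\subset M$ with $|S|\ge2$.

**Theorem B.** Every $n$-point metric space satisfies $d_1(M)\lesssim\log n$.

Theorem B is sharp by the examples above. Theorem A solves [DKO20, Problem 2.6] with no restriction on the basis: a family of spaces has bounded $d_1$ if and only if it has bounded $\tau$. It has further consequences.

- We have $d_1(M)\lesssim\mathrm{STD}(M)^6$, so stochastic trees give an isomorphism *onto* $\ell_1^{n-1}$.
- Closeness to $\ell_1$ is hereditary: $d_1(S)\lesssim d_1(M)^6$ for $S\subset M$.
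- The inequality $\sigma\lesssim\mathrm{STD}$ of [AM] improves to $\sigma\lesssim\tau\le\min(\mathrm{STD},d_1)$.
- By Lemma 1 below and duality, $\tau(M)$ is the absolute projection constant of $\mathrm{Lip}_0(M)$. So the $P_\lambda$ problem has a positive answer for these spaces.

### Ideas used from elsewhere

Lemma 2 uses the spanning tree argument of [DKO20]. We also use the rounding of Kleinberg and Tardos [KT], the random retractions of Lee and Naor [LN], and a finite form of Pełczyński's decomposition method. Spanners are built from random partitions in [FN], with logarithmic factors in their size that we must avoid.

Section 5 is inspired by the localization of electrical flows [SRS]. I recall the use of heat-kernel entropy in that setting from work of Gurel-Gurevich, Nachmias and Sachdeva. Apart from textbook facts, everything we need is proved below.

## 2. Preliminaries

All direct sums are $\ell_1$-sums, and $X\sim_DY$ means $d_{BM}(X,Y)\le D$. These constants multiply under composition. For a direct sum of isomorphisms one takes their maximum. Balls are closed, and $P(x)$ is the cell of a partition $P$ that contains $x$.

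The space of flows is isometric to $\ell_1^{\binom n2}$, and $\partial$ is a quotient map from it onto $\mathcal F(M)$.

**Lemma 1.** $\tau(M)$ is the least norm of a linear right inverse $R$ of $\partial$. It is also the least value of $\|J\|\|Q\|$ over all $m$ and all operators $J:\mathcal F(M)\to\ell_1^m$, $Q:\ell_1^m\to\mathcal F(M)$ with $QJ=I$. In particular, $\tau(M)\le d_1(M)$.

*Proof.* Each tree defines a right inverse by $R_T(\delta_x-\delta_y)=[x,y]_T$. For the first claim, we show that every right inverse is an affine combination of these.

Two right inverses differ by an operator $\mathcal F(M)\to\ker\partial$. For fixed $x$, the unit flows $\triangle_{xab}$ around triangles through $x$ span $\ker\partial$. So such operators are spanned by the maps $\mu\mapsto\mu(x)\triangle_{xab}$. Take a tree on $M\setminus\{x\}$ containing the edge $ab$, and attach $x$ to $a$ or to $b$ to obtain $T$ or $T'$. Then $(R_T-R_{T'})\mu=\mu(x)\triangle_{xab}$, as required.

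A right inverse gives the factorization $\partial R=I$. Conversely, given $J$ and $Q$, lift $Q$ one basis vector at a time to an operator $G$ with $\partial G=Q$ and $\|G\|=\|Q\|$. Then $GJ$ is a right inverse. ∎

Minimizing $\|R\|$ is a linear program of size polynomial in $n$.

**Lemma 2 (halving).** If $|S|\ge2$, there is a nonempty $S'\subset S$ with $|S'|\le|S|/2$ and $\mathcal F(S)\sim_5\mathcal F(S')\oplus\ell_1^{|S\setminus S'|}$.

*Proof.* Properly two-colour a minimum spanning tree of $S$, and let $S'$ be the smaller class. Every point is adjacent in this tree to one of its nearest neighbours. So each $x\notin S'$ has a nearest neighbour $\rho(x)\in S'$. Let $\rho$ be the identity on $S'$, and consider
$$\mu\mapsto\big(\rho_*\mu,\ (\mu(x)d(x,\rho x))_{x\notin S'}\big).$$
The image of $\delta_x-\delta_y$ has norm $d(\rho x,\rho y)+d(x,\rho x)+d(y,\rho y)\le5d(x,y)$. The inverse is $(\nu,a)\mapsto\nu+\sum_xa_xm_{x,\rho x}$, which has norm at most $1$. ∎

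**Lemma 3 (a hierarchy of linear size).** Suppose all nonzero distances in $M$ are at least $2$. There are successively coarser partitions $\mathcal P_0,\dots,\mathcal P_K$, where $\mathcal P_0$ consists of singletons and $K$ is the first index with $\mathcal P_K=\{M\}$. Each cell contains a centre, and we write $z_k(x)$ for the centre of $\mathcal P_k(x)$. They satisfy:

(a) $\sum_k2^{-k}d(x,z_k(x))\le4$ for every $x$.

(b) There is a graph with $n-1$ edges on $M$ that joins every $x$ to every $z_k(x)$ by a path of length at most $2^{k+1}$.

(c) Let $Z_k$ be the set of centres of $\mathcal P_k$ within distance $8\cdot2^k$ of another centre of $\mathcal P_k$. Then $\sum_{k=1}^K|Z_k|\le28n$.

*Proof.* At stage $k\ge1$, start from $\mathcal P_{k-1}$. While there are distinct cells $A,B$, with centres $z_A,z_B$, such that
$$|A|\le|B|\quad\text{and}\quad d(z_A,z_B)\le2^k/|A|,$$
absorb $A$ into $B$, keep the centre $z_B$, and record the edge $z_Az_B$. The result is $\mathcal P_k$.

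Let $k_0\le k_1\le\cdots$ be the stages at which the cell of $x$ is absorbed. At absorption number $i$ it has at least $2^i$ points. So the recorded path from $x$ to $z_k(x)$ has length at most $\sum_{i:k_i\le k}2^{k_i-i}$. This gives (a) and (b).

For (c), suppose that the cell of a centre $z$ is absorbed at stage $T_z$, when it has $s_z$ points. Call $z$ *late at $k$* if $0<T_z-k<5+\log_2s_z$. The absorbed cells with sizes in $[2^i,2^{i+1})$ are pairwise disjoint. Hence the number of late pairs $(z,k)$ is at most $\sum_{i\ge0}(6+i)2^{-i}n=14n$.

Let $z\ne z'$ be centres of $\mathcal P_k$, $k\ge1$, with $d(z,z')\le16\cdot2^k$, and suppose $z$ is absorbed first. Both survive stage $T_z-1\ge k$. The stopping rule gives $16\cdot2^k>2^{T_z-1}/s_z$, so $z$ is late at $k$.

Thus centres that are not late are more than $16\cdot2^k$ apart. Each such centre in $Z_k$ is within $8\cdot2^k$ of a late centre, and no late centre serves two of them. So $|Z_k|$ is at most twice the number of centres that are late at $k$. ∎

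## 3. From flows to random partitions

**Lemma 4 (local centring).** Let $u=(u_i)_{i\in I}:M\to\ell_1(I)$ be $L$-Lipschitz, with $I$ finite. Let $p_i\in M$ for $i\in I$, and let $r>0$. There are numbers $a_i$ such that
$$\sum_{i:\,d(z,p_i)\le r}|u_i(z)-a_i|\le10Lr\qquad\text{for all }z\in M.$$

*Proof.* Restrict each $a_i$ to $[\min u_i,\max u_i]$. By the minimax theorem it suffices, for each probability measure $\nu$ on $M$, to find $a$ with
$$\sum_i\int_{B(p_i,r)}|u_i-a_i|\,d\nu\le10Lr.\tag{2}$$

Put $w(p)=\nu(B(p,r))$. Scan the points in decreasing order of $w$, and keep a point if it is more than $2r$ from all points kept so far. The resulting set $H$ satisfies $\sum_{h\in H}w(h)\le1$. Every $p$ is within $2r$ of some $h\in H$ with $w(h)\ge w(p)$. Let $h(z)$ maximize $w$ on $H\cap B(z,3r)$. Then
$$w(h(z))\ge w(p)\qquad\text{whenever }z\in B(p,r).$$

Join $h,h'\in H$ if $d(h,h')\le7r$, and give this edge the weight $w(hh')=\min(w(h),w(h'))$. Let $T$ be a maximum-weight spanning forest of this graph. Rooting its components and charging each edge to its child shows that $\sum_{e\in T}w(e)\le1$. By maximality, the ends of any edge $e$ of the graph are joined in $T$ by edges of weight at least $w(e)$.

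Set $a_i=u_i(h(p_i))$. For $z\in B(p_i,r)$, the points $h(z)$ and $h(p_i)$ are equal or span an edge of weight at least $w(p_i)$. Therefore
$$|u_i(z)-a_i|\le|u_i(z)-u_i(h(z))|+\sum_{hh'\in T:\ w(hh')\ge w(p_i)}|u_i(h)-u_i(h')|.$$
Integrate over $B(p_i,r)$, which has measure $w(p_i)$, and sum over $i$. The left side of (2) is at most
$$\int\|u(z)-u(h(z))\|_1\,d\nu(z)+\sum_{hh'\in T}w(hh')\|u(h)-u(h')\|_1\le3Lr+7Lr.\qquad∎$$

**Proposition 5.** $\sigma(M)\lesssim\tau(M)$.

*Proof.* Let $R$ be a right inverse of $\partial$ with norm $\tau=\tau(M)\ge1$, and fix $o\in M$. For each ordered pair $i=(b,c)$ of distinct points, put
$$p_i=b,\qquad u_i(x)=d(b,c)\,R(\delta_x-\delta_o)(b,c).$$
Then $u$ is $2\tau$-Lipschitz into $\ell_1$. Pairing the identity $\partial R(\delta_x-\delta_y)=\delta_x-\delta_y$ with the $1$-Lipschitz function $(s-d(x,\cdot))_+$ gives
$$\min(s,d(x,y))\le\sum_{i:\,p_i\in B(x,s)}|u_i(x)-u_i(y)|.\tag{3}$$

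Fix $r>0$ and take the numbers $a_i$ from Lemma 4. With $\chi(t)=\min(1,(2-2t/r)_+)$, define
$$v_i(x)=\chi(d(x,p_i))\,|u_i(x)-a_i|.$$
Suppose that $\chi(d(x,p_i))\ge\chi(d(y,p_i))$. Then
$$|v_i(x)-v_i(y)|\le|u_i(x)-u_i(y)|+\frac{2d(x,y)}r\,\mathbf 1_{\{d(x,p_i)\le r\}}|u_i(x)-a_i|.$$
The symmetric bound holds in the other case. Summing and using Lemma 4, we get $\|v(x)-v(y)\|_1\le82\tau d(x,y)$.

Next we add coordinates where $v$ is small. Put $\psi(x)=(r/16-\|v(x)\|_1)_+$ and $Z=\{\psi>0\}$. If $x,y\in Z$ and $d(x,y)\le r/4$, then (3) with $s=r/4$ gives
$$d(x,y)\le\|v(x)\|_1+\|v(y)\|_1<r/8.$$
So $d(x,y)\le r/4$ is an equivalence relation on $Z$. For each class $C$, append the coordinate $\mathbf 1_C\psi$ to $v$, and call the resulting map $\tilde v$.

If $x,y$ lie in two different classes, the new coordinates contribute at most $r/8\le d(x,y)$ to $\|\tilde v(x)-\tilde v(y)\|_1$. Otherwise they contribute $|\psi(x)-\psi(y)|$. Thus $\tilde v$ is nonnegative and $O(\tau)$-Lipschitz, and $\|\tilde v(x)\|_1\ge r/16$ for all $x$. Each coordinate is supported on a set of diameter at most $2r$.

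Sample independent pairs $(i,t)$, with $i$ a uniform coordinate and $t$ uniform in $[0,\max_{j,x}\tilde v_j(x)]$. Assign each $x$ to the first sample with $t<\tilde v_i(x)$. This partitions $M$ into sets of diameter at most $2r$. Two points $x,y$ are separated with probability
$$\frac{\|\tilde v(x)-\tilde v(y)\|_1}{\|\max(\tilde v(x),\tilde v(y))\|_1}\lesssim\frac{\tau\, d(x,y)}r.\qquad∎$$

## 4. Proof of Theorem A

Write $\sigma=\sigma(M)$ and $\tau=\tau(M)$. Restricting partitions shows that $\sigma(S)\le\sigma$ for $S\subset M$.

**Lemma 6 (after [LN]).** For each nonempty $S\subset M$ there is a projection $\Pi$ of $\mathcal F(M)$ onto $\mathcal F(S)$ with $\|\Pi\|\le35\sigma$.

*Proof.* Take random partitions $P_k$ at the scales $2^k$, $k\in\mathbb Z$, as in the definition of $\sigma$. Take an independent uniform $\theta\in[0,1)$. For each nonempty $C\subset M$, fix a point $s(C)\in S$ nearest to $C$. For $x\notin S$ put
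$$k(x)=\lfloor\theta+\log_2d(x,S)\rfloor,\qquad\rho(x)=s(P_{k(x)}(x)).$$
Let $\rho$ be the identity on $S$. Then $d(x,\rho x)\le3d(x,S)$ for all $x$.

Let $\delta=d(x,y)$ and $t=d(x,S)\ge d(y,S)$. We always have $d(\rho x,\rho y)\le\delta+6t$, which is at most $13\delta$ if $t\le2\delta$.

If $t>2\delta$, then $d(y,S)\ge t/2$, so $k(x)\ne k(y)$ with probability at most $3\delta/t$. Since $2^{k(x)}\ge t/2$, the partition $P_{k(x)}$ separates $x$ and $y$ with probability at most $2\sigma\delta/t$. Hence $\mathbb E\,d(\rho x,\rho y)\le7(3+2\sigma)\delta$. Set $\Pi\mu=\mathbb E\,\rho_*\mu$. ∎

**Lemma 7 (a spanner of linear size).** Every $S\subset M$ carries a graph with at most $300|S|$ edges in which any $x,y\in S$ are joined by a path of length $\lesssim\sigma d(x,y)$.

*Proof.* *One scale.* Let $V\subset M$ and $r>0$. We construct a graph on $V$ with at most $10|V|$ edges that joins all pairs at distance at most $r$ by paths of length at most $120\sigma r$.

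Let $P_1,P_2,\dots$ be independent random partitions of $V$ into sets of diameter at most $D=20\sigma r$, each separating any such pair with probability at most $1/20$. Choose a hub in every cell, and let $h_j(x)$ be the hub of $P_j(x)$.

Put $B_x=B(x,r)\cap V$ and $b_x=|B_x|$. Call $j$ *good for $x$* if $P_j(x)$ contains at least three quarters of $B_x$. By Markov's inequality this fails with probability at most $1/5$. Let $G_x$ be the set of good indices $j\le\lceil\log_2b_x\rceil$.

For each $x$ with $G_x\neq\emptyset$, add one edge from $x$ to some $h_i(x)$ with $i\in G_x$. Also add the edges $h_i(x)h_j(x)$ for all $i<j$ in $G_x$. An edge of the second kind is determined by $i$, $j$ and the cell $P_i(x)\cap P_j(x)$ of the common refinement. This cell has at least $b_x/2\ge2^j/4$ points. So there are at most $\sum_j4j2^{-j}|V|=8|V|$ such edges.

Now let $0<d(x,y)\le r$ and $b_x\le b_y$. With probability at least $1-\frac25-\frac1{20}>\frac12$, a given $j$ is good for both points and $P_j(x)=P_j(y)$. If this happens for some $j\le\lceil\log_2b_x\rceil$, then $x$ and $y$ are joined through $h_j(x)$ by a path of length at most $6D$. Otherwise, which has probability at most $1/b_x$, add the edge $xy$. The expected number of these last edges is at most $|V|$. So some outcome gives the required graph.

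*All scales.* Rescale, and apply Lemma 3 to $S$. Take the graph of part (b), together with the one-scale graphs for $V=Z_k$ and $r=8\cdot2^k$, $1\le k\le K$. There are at most $281|S|$ edges.

Suppose $2^{k-1}<d(x,y)\le2^k$, and read $z_k=z_K$ if $k>K$. The centres $z_k(x)$ and $z_k(y)$ are within $5\cdot2^k$ of each other. So they coincide or both lie in $Z_k$. The path from $x$ to $y$ through these centres has length $\lesssim\sigma2^k$. ∎

**Corollary 8.** There is $1\le\Lambda\lesssim\tau\sigma^2$ with the following property. For every nonempty $S\subset M$, the identity of $\mathcal F(S)$ factors as $QJ$ through $\ell_1^{600\dim\mathcal F(S)}$, with $\|Q\|\le1$ and $\|J\|\le\Lambda$.

*Proof.* We may assume $|S|\ge2$. The flows supported on the graph of Lemma 7 form an $\ell_1$-space $E$ of dimension at most $300|S|\le600\dim\mathcal F(S)$. Every $\mu\in\mathcal F(S)$ is the boundary of a flow in $E$ of cost $\lesssim\sigma\|\mu\|$.

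Hence $\Pi\partial$ lifts, one basis vector at a time, to an operator $G$ from the flows on $M$ into $E$, with $\partial G=\Pi\partial$ and $\|G\|\lesssim\sigma^2$. Take $Q=\partial|_E$ and $J=GR|_{\mathcal F(S)}$, with $R$ optimal in Lemma 1. Pad $E$ with unused coordinates if necessary. ∎

**Proof of Theorem A.** By Lemma 1 and Proposition 5, it remains to prove $d_1(S)\lesssim\Lambda^2$.

Iterate Lemma 2 to get $S=S_0\supset S_1\supset\cdots$, keeping the sequence constant once it reaches a singleton. Put $X_j=\mathcal F(S_j)$ and $N_j=\dim X_j$. Then $N_{j+1}\le N_j/2$ and
$$X_j\sim_5X_{j+1}\oplus\ell_1^{N_j-N_{j+1}}.\tag{4}$$
Composing the first ten of these isomorphisms gives
$$X_0\sim_{5^{10}}X_{10}\oplus\ell_1^m,\qquad m=N_0-N_{10}\ge1023N_{10}.\tag{5}$$

We do not compose the remaining isomorphisms. Instead we take their direct sum. With $W=\bigoplus_{j>10}X_j$, the direct sum of (4) over $j\ge10$ is
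$$X_{10}\oplus W\sim_5W\oplus\ell_1^{N_{10}}.$$

We have $600\dim W\le600N_{10}\le m$. So Corollary 8 gives $J:W\to\ell_1^m$ and $Q:\ell_1^m\to W$ with $QJ=I$, $\|Q\|\le1$ and $\|J\|\le\Lambda$. Let $Y=\ker Q$. The map
$$v\mapsto\big(Qv,\ (v-JQv)/\Lambda\big)$$
from $\ell_1^m$ to $W\oplus Y$ has norm at most $3$. Its inverse $(w,y)\mapsto Jw+\Lambda y$ has norm at most $\Lambda$. Therefore
$$X_0\sim_{5^{10}}X_{10}\oplus\ell_1^m\sim_{3\Lambda}X_{10}\oplus W\oplus Y\sim_5\ell_1^{N_{10}}\oplus W\oplus Y\sim_{3\Lambda}\ell_1^{N_0}.\qquad∎$$

## 5. Proof of Theorem B

Theorem A and [FRT] give only $d_1(M)\lesssim\log^6n$. The sharp bound comes from the following statement.

**Proposition 9.** For every $n$-point metric space $M$, $n\ge2$, there is $m\le30n$ such that
$$d_{BM}\big(\mathcal F(M)\oplus\ell_1^m,\ \ell_1^{n-1+m}\big)\lesssim\log n.$$

To deduce Theorem B, apply (5) with $S=M$. If $N_{10}=0$ we are done. Otherwise (5) provides at least $1023N_{10}\ge30|S_{10}|$ spare coordinates, and Proposition 9 applied to $S_{10}$ finishes the proof.

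To prove the proposition, we treat the spare coordinates as extra vertices of an electrical network. Harmonic functions on the network give a basis that is good on average and depends continuously on the averaging weights. A fixed point argument then makes the bound uniform.

### 5.1. The network

Rescale $M$ so that Lemma 3 applies. For $1\le k\le K$ and $C\in\mathcal P_k$, call $(C,k)$ *isolated* if $d(C,M\setminus C)\ge2^k$. This includes $(M,K)$. If $(C,k)$ is not isolated, then its centre lies in $Z_k$, by Lemma 3(b). For a fixed set $C$, the indices $k$ for which $(C,k)$ is isolated form an interval.

Define a set $V$ of *virtual vertices* $v=(C_v,I_v)$ as follows:

- each non-isolated pair $(C,k)$ gives a vertex $(C,\{k\})$;
- each set $C$ with a nonempty interval $I$ of isolated indices gives one vertex $(C,I)$.

The hierarchy has fewer than $2n$ distinct cells, so $m:=|V|\le30n$.

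Put $\Omega=M\sqcup V$. For $x\in M$ set $C_x=\{x\}$ and $I_x=\{0\}$. Then:

- for each $k$, the sets $C_v$ with $k\in I_v$ are the cells of $\mathcal P_k$, each occurring once;
- for each $x$, the intervals $I_v$ with $x\in C_v$ partition $\{0,\dots,K\}$.

Write $j(v)=\min I_v$ and $k(v)=\max I_v$. Exactly one vertex, the *root*, has $k(v)=K$.

Let $X=\mathcal F(M)\oplus\ell_1(V)$. Its unit ball is the absolutely convex hull of the set $\mathcal A$ consisting of the unit vectors $e_v$, $v\in V$, and one vector $m_{xy}$ for each unordered pair.

Fix strictly positive probability vectors $w$ on $\mathcal A$ and $\pi$ on $M$. Give $\Omega$ the following conductances:

- $c^0_{xy}=w_{xy}/d(x,y)^2$ between distinct $x,y\in M$;
- $\pi(x)\sum_{j\in I_v}4^{-j}$ between $v\in V$ and $x\in C_v$.

Let $L$ be the Laplacian of this connected network. Thus $Lh(u)$ is the sum of conductance times $h(u)-h(u')$ over the neighbours $u'$ of $u$. Let $q(h,h')=\sum_\Omega h'\,Lh$ be the energy form, and write $q(h)=q(h,h)$.

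For $v\in V$, let $A_vh$ be the $\pi$-average of $h$ on $C_v$. Put
$$g_v=\pi(C_v)\sum_{j\in I_v}4^{-j},\qquad \ell_v=\sqrt{w_v/g_v},\qquad c_{xy}=c^0_{xy}+\sum_{v\in V:\ x,y\in C_v}g_v\frac{\pi(x)\pi(y)}{\pi(C_v)^2}.$$
Then $Lh(v)=g_v(h(v)-A_vh)$ for $v\in V$. We identify functions on $\Omega$, modulo constants, with $X^*$ by
$$\langle h,m_{xy}\rangle=\frac{h(x)-h(y)}{d(x,y)},\qquad\langle h,e_v\rangle=\frac{h(v)-A_vh}{\ell_v}.$$
Splitting the energy at each virtual vertex into a variance and a squared mean gives
$$q(h)=\sum_{a\in\mathcal A}\tilde w_a\langle h,a\rangle^2,\quad\text{where }\tilde w_{xy}=c_{xy}d(x,y)^2\ge w_{xy},\ \ \tilde w_v=w_v.\tag{6}$$

For functions on $M$, define $\Delta f(x)=\pi(x)^{-1}\sum_yc_{xy}(f(x)-f(y))$. Substituting the definitions gives, for every $h$ on $\Omega$,
$$\Delta(h|_M)=\sum_{v\in\Omega}Lh(v)\,\frac{\mathbf 1_{C_v}}{\pi(C_v)}.\tag{7}$$

Finally put $\eta(x)=\sum_yc_{xy}d(x,y)^2$. In a cell with centre $z$ we have $d(x,y)^2\le2d(x,z)^2+2d(y,z)^2$. So Lemma 3(a) gives
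$$\sum_x\eta(x)\le2+4\sum_x\pi(x)\sum_k4^{-k}d(x,z_k(x))^2\le66.\tag{8}$$
Call $(w,\pi)$ *balanced* if $\eta(x)\le132\,\pi(x)$ for all $x$.

### 5.2. The basis

Let $\Omega_k=\{v:k(v)\ge k\}$. For $v\in\Omega_k$, let $h_v^k$ be the function that equals $\mathbf 1_{\{v\}}$ on $\Omega_k$ and satisfies $Lh_v^k=0$ off $\Omega_k$. It minimizes $q$ among functions with these values on $\Omega_k$. By the maximum principle, $h_v^k\ge0$ and $\sum_{v\in\Omega_k}h_v^k=1$.

The matrix $q(h^k_u,h^k_v)=Lh_u^k(v)$, indexed by $u,v\in\Omega_k$, is therefore symmetric, with nonpositive off-diagonal entries and zero row sums. Hence
$$\sum_{u\in\Omega_k}|Lh_u^k(v)|=\sum_{u\in\Omega_k}|Lh_v^k(u)|=2q(h_v^k).\tag{9}$$

Let $U$ be $\Omega$ without the root, and put $h_u=h_u^{k(u)}$. The functions $(h_u)_{u\in U}$ vanish at the root and are triangular with respect to $k(u)$. So they form a basis of $X^*$. Let $(b_u)$ be the dual basis of $X$, and define
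$$D_a=\sum_{u\in U}|\langle h_u,a\rangle|\,\|b_u\|\qquad(a\in\mathcal A).$$
The numbers $D_a$ are continuous in $(w,\pi)$. The map $\mu\mapsto(\langle h_u,\mu\rangle\|b_u\|)_u$ is noncontracting into $\ell_1(U)$, so
$$d_{BM}(X,\ell_1^{\dim X})\le\max_aD_a.\tag{10}$$

Put $\alpha_u=\sum_a\tilde w_a|\langle h_u,a\rangle|$ for $u\in U$, and $\omega_v=4^{-k(v)}\pi(C_v)$ for $v\in\Omega$.

**Lemma 10.** $\sum_aw_aD_a\le5\sum_{u\in U}\alpha_u^2/\omega_u$.

*Proof.* Let $\Gamma=(q(h_u,h_v))_{u,v\in U}$. If $k(u)<k(v)$, then $h_u$ vanishes on the support of $Lh_v$, so $\Gamma_{uv}=0$. Thus $\Gamma$ is block diagonal and positive definite, with nonpositive off-diagonal entries. The Neumann series $\Gamma^{-1}=\varepsilon\sum_{i\ge0}(I-\varepsilon\Gamma)^i$, for small $\varepsilon>0$, shows that $\Gamma^{-1}$ has nonnegative entries.

By (6), $b_u=\sum_v(\Gamma^{-1})_{uv}\sum_a\tilde w_a\langle h_v,a\rangle a$. Hence $\|b_u\|\le(\Gamma^{-1}\alpha)_u$, and
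$$\sum_aw_aD_a\le\sum_u\alpha_u\|b_u\|\le\alpha^{T}\Gamma^{-1}\alpha.$$

It remains to show that $\Gamma\succeq\frac15\operatorname{diag}(\omega_u)$, which we do block by block. Let $h=\sum_{k(u)=k}s_uh_u$ with $k<K$. It equals $s_u$ at $u$ and vanishes on $\Omega_{k+1}$.

Each $x\in C_u$ has an edge of conductance at least $4^{-k-1}\pi(x)$ to $\Omega_{k+1}$. Also, either $x=u$, or $x$ has an edge of conductance at least $4^{-k}\pi(x)$ to $u$. These sets $C_u$ are disjoint, so
$$q(h)\ge\sum_{k(u)=k}\sum_{x\in C_u}4^{-k}\pi(x)\Big[(s_u-h(x))^2+\tfrac14h(x)^2\Big]\ge\frac15\sum_{k(u)=k}\omega_us_u^2.\qquad∎$$

### 5.3. Flux and entropy estimates

Throughout this subsection, $(w,\pi)$ is balanced. Put $F_{uv}=|Lh_u(v)|$ for $u\in U$ and $v\in\Omega$. If $k(v)>k(u)$, then $h_u(v)=0$, so
$$F_{uv}=\Big(\sum_{j\in I_v}4^{-j}\Big)\int_{C_v}h_u\,d\pi.\tag{11}$$

**Lemma 11.** For $u\in U$, $v\in\Omega$ and $0\le k<K$,
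$$\sum_{v'\in\Omega}F_{uv'}\lesssim\omega_u,\qquad\int_Mh_u\,d\pi\lesssim\pi(C_u),\tag{12}$$
$$\sum_{u':\,k(u')=k}F_{u'v}\lesssim\pi(C_v)\sum_{j\in I_v,\ j\ge k}4^{-j}.\tag{13}$$

*Proof.* We first show that
$$q(h_v^k)\lesssim\omega_v\qquad\text{whenever }k\in I_v.\tag{14}$$
If $v=x\in M$, then $q(\mathbf 1_{\{x\}})\le\eta(x)+\pi(x)\lesssim\omega_x$. If $v\in V$ and $|I_v|=1$, then $q(\mathbf 1_{\{v\}})=g_v=\omega_v$.

In the remaining case, $d(C_v,M\setminus C_v)\ge2^{k(v)}$. Consider the indicator of
$$C_v\cup\{v\}\cup\{v'\in V:\ C_{v'}\subset C_v,\ k(v')<j(v)\}.$$
It agrees with $\mathbf 1_{\{v\}}$ on $\Omega_k$. Only two kinds of edges leave this set. The edges from $C_v$ to $M\setminus C_v$ have total conductance at most $4^{-k(v)}\sum_{x\in C_v}\eta(x)\lesssim\omega_v$. The edges from $C_v$ to virtual vertices $v'$ with $j(v')>k(v)$ have total conductance at most $\pi(C_v)\sum_{j>k(v)}4^{-j}\le\omega_v$. Minimality of $h_v^k$ now gives (14) in all cases.

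The first bound in (12) follows from (9) and (14). For the second, sum (11) over the vertices $v$ with $k(u)+1\in I_v$. Their cells partition $M$, so $4^{-k(u)-1}\int h_u\,d\pi\lesssim\omega_u$.

For (13) there are three cases. If $k>k(v)$, the left side is zero. If $k\in I_v$, use (9) and (14). If $k<j(v)$, use (11) and $\sum_{k(u')=k}h_{u'}\le1$. ∎

For functions on $M$, define the seminorm
$$\Phi(f)=\sum_{\{x,y\}}c_{xy}\,d(x,y)\,|f(x)-f(y)|.$$
For $z\in M$, put $\beta_k(z)=\Phi\big((I+4^k\Delta)^{-1}(\mathbf 1_{\{z\}}/\pi(z))\big)$.

**Lemma 12.** $\sum_{k\ge0}4^k\int\beta_k^2\,d\pi\lesssim\log n$.

*Proof.* Let $p_{t,z}=e^{-t\Delta}(\mathbf 1_{\{z\}}/\pi(z))$. This is a probability density with respect to $\pi$, and it is strictly positive for $t>0$. The function
$$H(t)=\sum_z\pi(z)\int p_{t,z}\log p_{t,z}\,d\pi$$
is continuous and nonnegative, and $H(0)=\sum_z\pi(z)\log(1/\pi(z))\le\log n$. For $t>0$ we have $-H'(t)=\sum_z\pi(z)\mathcal I(p_{t,z})$, where
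$$\mathcal I(p)=\sum_{\{x,y\}}c_{xy}(p(x)-p(y))(\log p(x)-\log p(y)).$$

The logarithmic mean is at most the arithmetic mean. So Cauchy–Schwarz and balance give, for any positive density $p$,
$$\Phi(p)^2\le\mathcal I(p)\sum_{\{x,y\}}c_{xy}d(x,y)^2\,\frac{p(x)+p(y)}2=\frac{\mathcal I(p)}2\sum_x\eta(x)p(x)\le66\,\mathcal I(p).$$
Consequently
$$\sum_z\pi(z)\int_0^\infty\Phi(p_{t,z})^2\,dt\le66\log n.$$

Since $(I+4^k\Delta)^{-1}=\int_0^\infty e^{-s}e^{-4^ks\Delta}\,ds$, we have $\beta_k(z)\le\int_0^\infty e^{-s}\Phi(p_{4^ks,z})\,ds$. Apply Cauchy–Schwarz, using $\int_0^\infty e^{-s}s^{-1/2}ds<2$, and substitute $t=4^ks$. This gives
$$4^k\beta_k(z)^2\le2\int_0^\infty(t/4^k)^{1/2}e^{-t/4^k}\,\Phi(p_{t,z})^2\,dt.$$
The sum $\sum_k(t/4^k)^{1/2}e^{-t/4^k}$ is bounded uniformly in $t$, and the lemma follows. ∎

**Lemma 13.** There is an absolute constant $C_0$ such that $\sum_aw_aD_a\le C_0\log n$ for every balanced pair $(w,\pi)$.

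*Proof.* By definition, $\alpha_u=\Phi(h_u|_M)+\sum_{v\in V}F_{uv}\ell_v$. We bound the contributions of the two terms to the sum in Lemma 10.

*First term.* For $k(u)=k$, put $\theta_u=|(I+4^k\Delta)(h_u|_M)|$. By (7) and (12), $\int\theta_u\,d\pi\lesssim\pi(C_u)$. By (7) and (13), for every $x\in M$,
$$\sum_{k(u)=k}\theta_u(x)\lesssim1+4^k\sum_{v:\,x\in C_v}\ \sum_{j\in I_v,\ j\ge k}4^{-j}\lesssim1.$$
Applying $(I+4^k\Delta)^{-1}$ and the triangle inequality gives $\Phi(h_u|_M)\le\int\beta_k\theta_u\,d\pi$. By Cauchy–Schwarz, $\Phi(h_u|_M)^2\lesssim\pi(C_u)\int\beta_k^2\theta_u\,d\pi$. Lemma 12 now yields
$$\sum_u\frac{\Phi(h_u|_M)^2}{\omega_u}\lesssim\sum_k4^k\int\beta_k^2\,d\pi\lesssim\log n.$$

*Second term.* Put $r_{uv}=2^{(j(v)-k(u))_+}$. For each $j$, the cells $C_v$ with $j(v)=j$ are disjoint. So (11) and (12) give
$$\sum_{v\in V}F_{uv}r_{uv}\lesssim\omega_u+\sum_{j>k(u)}2^{j-k(u)}4^{-j}\int h_u\,d\pi\lesssim\omega_u.$$
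For $v\in V$, (13) gives
$$\sum_u\frac{F_{uv}}{r_{uv}}\lesssim\sum_{k<j(v)}2^{k-j(v)}g_v+\sum_{k\in I_v}4^{-k}\pi(C_v)\lesssim g_v.$$
By Cauchy–Schwarz and these two bounds,
$$\sum_u\frac1{\omega_u}\Big(\sum_{v\in V}F_{uv}\ell_v\Big)^2\lesssim\sum_u\sum_{v\in V}\frac{F_{uv}}{r_{uv}}\,\ell_v^2\lesssim\sum_{v\in V}g_v\ell_v^2=\sum_{v\in V}w_v\le1.\qquad∎$$

### 5.4. The fixed point

**Proof of Proposition 9.** Let $\xi$ and $\zeta$ be arbitrary probability vectors on $\mathcal A$ and $M$. Run the construction above with
$$w_a=\frac{\xi_a}2+\frac1{2|\mathcal A|},\qquad\pi(x)=\frac{\zeta(x)}2+\frac1{2n}.$$
Put $\psi_a=(D_a-2C_0\log n)_+$. As in Nash's proof of the existence of equilibria, consider the map
$$(\xi,\zeta)\longmapsto\Big(\frac{\xi+\psi}{1+\sum_a\psi_a},\ \frac{\eta}{\sum_x\eta(x)}\Big).$$
It is a continuous self-map of a product of two simplices. By Brouwer's theorem it has a fixed point.

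At the fixed point, (8) gives $\eta\le66\zeta\le132\pi$, so $(w,\pi)$ is balanced. Also $\psi=(\sum_a\psi_a)\,\xi$. If $\psi\ne0$, then $\xi$ is supported on $\{a:D_a>2C_0\log n\}$, and so
$$\sum_aw_aD_a\ge\frac12\sum_a\xi_aD_a>C_0\log n.$$
This contradicts Lemma 13. Hence $D_a\le2C_0\log n$ for every $a$. By (10), Proposition 9 follows, and with it Theorem B. ∎

## 6. What remains open

I do not claim that the exponent $6$ in Theorem A is optimal. The bases constructed here need not be stochastic, so the companion question of [MT], whether $sd_1(M)\lesssim\log n$, is not settled.

The question of Baudier and Schlumprecht [MT, Question 1.2], whether bounded $d_1$ implies bounded $\mathrm{STD}$, also remains open. Theorem A proves its converse. It also reduces the question to a comparison of two linear programs, those defining $\tau$ and $\mathrm{STD}$.

## References

[AM] R. J. Aliaga and R. Medina, *Nagata dimension, separation modulus and stochastic embeddings into trees*, arXiv:2611.15672.

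[BM] *Banach–Mazur distance and related methods of comparing convex bodies*, arXiv:2611.21947.

[DKO20] S. J. Dilworth, D. Kutzarova and M. I. Ostrovskii, *Lipschitz-free spaces on finite metric spaces*, Canad. J. Math. 72 (2020); arXiv:1807.03814.

[DKO21] S. J. Dilworth, D. Kutzarova and M. I. Ostrovskii, *Analysis on Laakso graphs with application to the structure of transportation cost spaces*, Positivity 25 (2021), 1403–1435.

[FN] A. Filtser and O. Neiman, *Light spanners for high dimensional norms via stochastic decompositions*, arXiv:1804.07456.

[FRT] J. Fakcharoenphol, S. Rao and K. Talwar, *A tight bound on approximating arbitrary metrics by tree metrics*, J. Comput. System Sci. 69 (2004).

[GO] C. Gartland and M. Ostrovskii, *Lower estimates for $L_1$-distortion of transportation cost spaces*, arXiv:2602.14852.

[KT] J. Kleinberg and É. Tardos, *Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields*, J. ACM 49 (2002), 616–639.

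[LN] J. R. Lee and A. Naor, *Extending Lipschitz functions via random metric partitions*, Invent. Math. 160 (2005).

[MT] R. Medina and G. Tresch, *Transportation cost spaces and stochastic trees*, arXiv:2501.08656.

[SRS] A. Schild, S. Rao and N. Srivastava, *Localization of electrical flows*, SODA 2018.
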